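\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Invariant Mixtures and the Sharp Constant $\pi/2$ for\\
Fixed Points of Uniformly Lipschitzian Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fixed point theorems for nonexpansive maps dispense with compactness, and one
would like to know how much expansion they can tolerate. We study self-maps of a
bounded closed convex subset of a Hilbert space whose iterates are all
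$k$-Lipschitz. It has been known since the 1970s that such a map has a fixed
point when $k<\sqrt2$ and need not have one when $k=\pi/2$. We close this gap by
proving that a fixed point exists for every $k<\pi/2$. Our argument replaces the
minimax radius of an orbit with its dual quantity, the variance of a mixture. We
spread the mass of an invariant mixture along the segments leading to its
barycenter and then let the map act. This produces another invariant mixture,
whose variance is at most $(2k/\pi)^2$ times the original one. We also determine
exactly how far away the fixed points can be. If a ball of radius $\rho$ contains
an orbit, the distance from its center to the fixed point set is at most
$\rho/\sigma$, where $\sin(\pi\sigma/2)=k\sigma$, and equality can occur. The
threshold $\pi/2$ extends to left amenable semigroups acting on complete CAT(0)
spaces, and the fixed point set is a H\"older retract throughout this range.
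\end{abstract}

\section{Introduction}\label{sec:intro}

A basic goal of metric fixed point theory is to find conditions on distances that
can take the place of compactness. The model result is the theorem of
\citet{browder1965}: a nonexpansive self-map of a nonempty bounded closed convex
subset of a Hilbert space has a fixed point. The conclusion fails if the
Lipschitz constant of the map is allowed to exceed one by any amount.
\citet{goebel1973} discovered that some expansion is harmless if it does not
accumulate under iteration. They called a map $T$ \emph{uniformly
$k$-Lipschitzian} if
\[
\|T^nx-T^ny\|\le k\,\|x-y\|\qquad\text{for all $x$, $y$ and all $n\ge1$},
\]
and proved that, in Hilbert space, a fixed point exists when $k<\sqrt5/2$.

Our subject is the best constant in this theorem. \citet{lifshitz1975} raised the
bound to $\sqrt2$. In the other direction, the unit ball of $\ell_2$ admits a
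uniformly $(\pi/2)$-Lipschitzian map without fixed points \citep{baillon1979}.
What happens for $\sqrt2\le k<\pi/2$ is a classical open question
\citep[see][Chapter~16]{goebel1990}, and to our knowledge neither bound has been
improved since. We prove that the answer is $\pi/2$
(Section~\ref{subsec:threshold}).

Our starting point is the minimax identity that \citet{zhang2024} use to combine
treatment effect models from several sites. For finitely many points of a Hilbert
space, the center with the smallest worst-case squared error is a weighted
average of the points, and that error equals the variance of the least favorable
weights. A question about enclosing balls thus becomes a question about mixtures.
The classical fixed point arguments also rely on enclosing balls: they pass from
an orbit to its center and show that the orbit of the center is smaller. We move
this argument to the side of mixtures, and measure progress by the variance of a
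mixture that is invariant under the map.

The advantage is that mixtures can be averaged. We can therefore use every point
of the segments that join the center to the orbit, rather than the center alone.
An iterate of $T$ sends each segment to a curve whose endpoints, seen from the
center, are orthogonal on average. A curve that turns through a right angle while
staying at distance $r$ from the center has length at least $\pi r/2$. The chord
between its endpoints may have length only $\sqrt2\,r$. This accounts for the
difference between our constant and the classical one
(Section~\ref{sec:comparison}).

The same approach gives more than existence. It applies to left amenable
semigroups acting on complete CAT(0) spaces, and it only needs a bound on the mean
square of the Lipschitz constants. In Hilbert space, it yields a bound on the
distance to the fixed point set (Section~\ref{subsec:local}), which a family of
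examples shows to be exact for every $1<k<\pi/2$ (Section~\ref{sec:examples}). It
also yields a H\"older continuous retraction onto that set
(Section~\ref{subsec:retract}).

\subsection*{Related Literature}

The closest earlier results all stop at $\sqrt2$. \citet{downing1982} and
\citet{ishihara1987} extended the theorem of Lifshitz to left reversible
semigroups, and \citet{mizoguchi1990} replaced the uniform bound on the Lipschitz
constants with a mean-square bound. \citet{dhompongsa2006} obtained the constant
$\sqrt2$ in CAT(0) spaces. \citet{sedlak2007} showed that fixed point sets of
uniformly Lipschitzian maps are retracts when $k$ is close to one, and
\citet{wisnicki2014} constructed H\"older retractions for left amenable semigroups
in Hilbert space when $k<\sqrt2$. For single maps and for discrete left amenable
semigroups, we raise each of these thresholds to its optimal value. We do not
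treat left reversible semigroups that fail to be left amenable. For constants in
other Banach spaces, see \citet{lim1983} and \citet{casini1985}.

Several of our ingredients are borrowed. The duality between enclosing balls and
mixtures goes back, in finite dimensions, to \citet{elzinga1972}. Centers of
orbits were introduced by \citet{edelstein1972}, and barycenters of orbits under
an invariant mean appear in \citet{takahashi1981}. The scheme of constructing a
Cauchy sequence of centers is that of \citet{goebel1973}, and our passage from
this sequence to a H\"older retraction follows \citet{wisnicki2014}. Lengths of
curves that avoid a ball have been used for Lipschitz involutions
\citep{koter1986} and for retractions onto the sphere \citep{goebel1990}.
Transferring Wirtinger-type inequalities to CAT(0) spaces by planar majorization
is an idea of \citet{gromov2004}. What we add is an operation on the class of all
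invariant mixtures that contracts the variance at the optimal rate.

\section{Fixed Points from Invariant Mixtures}\label{sec:main}

This section introduces invariant mixtures and states our results. Nothing
essential is lost on a first reading by taking $X$ to be a bounded closed convex
subset of a Hilbert space and $S$ to consist of the iterates of one map.

\subsection{Setup}\label{subsec:setup}

Let $(X,d)$ be a nonempty \emph{Hadamard space}, that is, a complete CAT(0) space.
Any two points $x,y$ are then joined by a unique constant-speed geodesic
$t\mapsto[x,y]_t$, $t\in[0,1]$, and for every $w\in X$,
\begin{equation}\label{eq:cat}
d(w,[x,y]_t)^2\le(1-t)\,d(w,x)^2+t\,d(w,y)^2-t(1-t)\,d(x,y)^2 .
\end{equation}
Every closed convex subset of a Hilbert space is an example, with
$[x,y]_t=(1-t)x+ty$. We take Hilbert spaces to be real.

A semigroup $S$ acts on $X$ by Lipschitz maps, with $(us)x=u(sx)$. We write $L(s)$
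for the Lipschitz constant of $s$, $Sx=\{sx:s\in S\}$ for the orbit of $x$, and
$\Fix(S)$ for the set of common fixed points.

A \emph{mean} on a set $\Omega$ is a linear functional $\nu$ on the bounded real
functions on $\Omega$ such that $\nu(f)\le\sup f$. Means are positive, have total
mass one, and satisfy the Cauchy--Schwarz inequality. We write
$\nu_\omega f(\omega)$ to display the variable. Iterated means are evaluated from
the inside out, and we never exchange their order. To avoid questions of
measurability, we extend the Riemann integral to a mean on $[0,1]$ by the
Hahn--Banach theorem and keep the notation $\int_0^1\cdot\,dt$.

\begin{assumption}[Left amenability]\label{ass:amen}
There is a mean $m$ on $S$ such that $m_sf(us)=m_sf(s)$ for all $u\in S$ and all
bounded $f$.
\end{assumption}

\begin{assumption}[Bounded orbits]\label{ass:bdd}
For every bounded set $B\subset X$, the set $SB=\{sx:s\in S,\ x\in B\}$ is bounded.
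\end{assumption}

\begin{assumption}[Mean-square Lipschitz bound]\label{ass:lip}
There is a number $k\in[1,\pi/2)$ such that $m(g)\le k^2$ for every bounded
function $g$ on $S$ with $g(s)\le L(s)^2$ for all $s$.
\end{assumption}

Assumption~\ref{ass:amen} holds for every commutative semigroup \citep{day1957}.
For the iterates of one map, $m$ is a Banach limit. Assumption~\ref{ass:bdd} holds
if $X$ is bounded, and also if $\sup_sL(s)<\infty$ and one orbit is bounded.
Assumption~\ref{ass:lip} reads $m_sL(s)^2\le k^2$ when $L$ is bounded, and it holds
in particular if $L(s)\le k$ for all $s$. Throughout, we put
\[
\alpha:=2k/\pi<1 .
\]

\subsection{Invariant Mixture Framework}\label{subsec:framework}

For points $\tau_1,\dots,\tau_N$ of a Hilbert space, Theorem~1 of
\citet{zhang2024} and its proof give
\begin{equation}\label{eq:dual}
\min_x\ \max_{i}\ \|x-\tau_i\|^2
=\max_{q}\ \Big\{\sum_iq_i\|\tau_i\|^2-\Big\|\sum_iq_i\tau_i\Big\|^2\Big\},
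\end{equation}
where $q$ ranges over probability vectors, and the optimal $x$ is the barycenter
$\sum_iq_i\tau_i$ of an optimal $q$. The expression in braces is the variance of
the mixture with weights $q$. We keep this objective, but evaluate it at weights
that the action leaves unchanged. Since orbits need not be relatively compact, we
allow the weights to be finitely additive.

\begin{definition}[Invariant mixture]\label{def:mix}
A \emph{mixture} is a linear functional $\mu$ on the real functions on $X$ that are
bounded on bounded sets, such that for some nonempty bounded set $A\subset X$ we
have $\mu(f)\le\sup_Af$ for all $f$. We say that $A$ \emph{carries} $\mu$. The
mixture is \emph{invariant} if $\mu_yf(sy)=\mu_yf(y)$ for all $s\in S$ and all $f$.
\end{definition}

A mixture carried by $A$ depends only on the values of $f$ on $A$, so it can be
regarded as a mean on $A$. Under Assumptions~\ref{ass:amen} and~\ref{ass:bdd},
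every $x\in X$ defines an invariant mixture carried by its orbit, namely
$\mu^x(f):=m_sf(sx)$. The next lemma collects two standard facts.

\begin{lemma}[Barycenter and variance]\label{lem:bary}
\leavevmode
\begin{enumerate}
\item[(a)] For every mixture $\mu$, the function $x\mapsto\mu_y\,d(x,y)^2$ has a
unique minimizer $z(\mu)$. Its minimum value $V(\mu)$ satisfies
\begin{equation}\label{eq:var}
V(\mu)+d(x,z(\mu))^2\le\mu_y\,d(x,y)^2\qquad\text{for all }x\in X .
\end{equation}
If $X$ is a closed convex subset of a Hilbert space $H$, then $z(\mu)$ is the
average of $y$ under $\mu$, and \eqref{eq:var} is an equality for all $x\in H$.
\item[(b)] If $\mu_j$ are invariant mixtures with $V(\mu_j)\to0$ and
$z(\mu_j)\to p$, then $p\in\Fix(S)$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:bary}. We call $z(\mu)$ the \emph{barycenter} and
$V(\mu)$ the \emph{variance} of $\mu$. Inequality~\eqref{eq:var} contains the half
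of \eqref{eq:dual} that we need: the variance is at most the squared radius of any
ball that carries the mixture. Part~(b) reduces the search for a fixed point to a
search for invariant mixtures of small variance. We obtain them by iterating the
following operation.

\begin{definition}[Segment update]\label{def:update}
For an invariant mixture $\mu$ with barycenter $z$, define
\begin{equation}\label{eq:update}
\mu^+(f):=m_s\,\mu_y\int_0^1f\big(s[z,y]_t\big)\,dt .
\end{equation}
\end{definition}

In words, we draw $y$ from $\mu$, replace it with a uniformly chosen point of the
segment from $z$ to $y$, and apply an element of $S$ drawn from $m$.

\subsection{The Sharp Threshold}\label{subsec:threshold}

We first bound the mean squared distance from a curve to a point in terms of the
speed and the endpoints of the curve. The constant $\pi/2$ enters here.

\begin{proposition}[Arc inequality]\label{prop:arc}
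Let $z\in X$ and let $\gamma:[0,1]\to X$ be $L$-Lipschitz. Then
\begin{equation}\label{eq:arc}
\int_0^1d(z,\gamma_t)^2\,dt\le\frac{4}{\pi^2}L^2
+\frac2\pi\Big\{d(z,\gamma_0)^2+d(z,\gamma_1)^2-d(\gamma_0,\gamma_1)^2\Big\}.
\end{equation}
\end{proposition}

The proof is in Appendix~\ref{app:arc}. Equality holds for a quarter circle
centered at $z$ and traversed at constant speed.

In Hilbert space, the term in braces is $2\langle\gamma_0-z,\gamma_1-z\rangle$. For
the curves $\gamma_t=s[z,y]_t$ in \eqref{eq:update}, this is
$2\langle sz-z,sy-z\rangle$. Because $\mu$ is invariant, the average of $sy$ over
$y$ is $z$ for every fixed $s$. The term in braces therefore vanishes on average,
which leads to the following estimate.

\begin{proposition}[Variance contraction]\label{prop:contract}
Under Assumptions~\ref{ass:amen}--\ref{ass:lip}, if $\mu$ is an invariant mixture,
then so is $\mu^+$, and
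\begin{equation}\label{eq:contract}
V(\mu^+)+d\big(z(\mu),z(\mu^+)\big)^2\le\alpha^2\,V(\mu).
\end{equation}
\end{proposition}

The proof is in Appendix~\ref{app:contract}. Iterating \eqref{eq:contract} gives
our main result.

\begin{theorem}[Fixed points below $\pi/2$]\label{thm:main}
Under Assumptions~\ref{ass:amen}--\ref{ass:lip}, $\Fix(S)$ is nonempty. More
precisely, let $\mu_0$ be an invariant mixture and put $\mu_{j+1}=\mu_j^+$. Then the
barycenters $z(\mu_j)$ converge to a point $p\in\Fix(S)$, and
\begin{equation}\label{eq:rate}
d(z(\mu_j),p)\le\frac{\alpha^{j+1}}{\sqrt{1-\alpha^2}}\,\sqrt{V(\mu_0)}
\qquad\text{for all }j\ge0 .
\end{equation}
If a ball with center $c$ and radius $\rho$ contains an orbit, then
$\dist(c,\Fix(S))\le\rho/\sqrt{1-\alpha^2}$.
\end{theorem}

\begin{corollary}[Single maps]\label{cor:single}
A map $T:X\to X$ has a fixed point under either of the following conditions:
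\begin{enumerate}
\item[(a)] all iterates of $T$ are $k$-Lipschitz for some $k<\pi/2$, and some orbit
is bounded;
\item[(b)] $X$ is bounded, $T$ is Lipschitz, and
$\displaystyle\liminf_{N\to\infty}\ \inf_{j\ge0}\ \frac1N\sum_{n=j+1}^{j+N}L(T^n)^2<\frac{\pi^2}{4}$.
\end{enumerate}
\end{corollary}

Both results are proved in Appendix~\ref{app:main}. Combined with Baillon's
example, recalled in Proposition~\ref{prop:baillon}, part~(a) answers the question
of Section~\ref{sec:intro}. Every uniformly $k$-Lipschitzian self-map of every
nonempty bounded closed convex subset of $\ell_2$ has a fixed point if and only if
$k<\pi/2$.

\subsection{Exact Localization in Hilbert Space}\label{subsec:local}

Theorem~\ref{thm:main} suggests that the fixed points may move far from a given
orbit as $k$ approaches $\pi/2$. In Hilbert space, we can determine the worst case
for every $k$. The function
\[
\kappa(\sigma):=\frac{\sin(\pi\sigma/2)}{\sigma},\qquad 0<\sigma\le1,
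\]
decreases strictly from $\pi/2$ to $1$. Hence each $k\in[1,\pi/2)$ equals
$\kappa(\sigma)$ for exactly one $\sigma$.

\begin{theorem}[Distance to the fixed point set]\label{thm:local}
Let $X$ be a closed convex subset of a Hilbert space $H$. Suppose that
Assumptions~\ref{ass:amen}--\ref{ass:lip} hold, and let $\kappa(\sigma)=k$. Then
every invariant mixture $\mu$ satisfies
\begin{equation}\label{eq:local1}
\dist\big(z(\mu),\Fix(S)\big)\le\frac{\sqrt{1-\sigma^2}}{\sigma}\,\sqrt{V(\mu)} .
\end{equation}
If a ball with center $c\in H$ and radius $\rho$ contains an orbit, then
\begin{equation}\label{eq:local2}
\dist\big(c,\Fix(S)\big)\le\rho/\sigma .
\end{equation}
\end{theorem}

The proof is in Appendix~\ref{app:local}. Instead of averaging over $t$ in
\eqref{eq:update}, it selects the value of $t$ that best balances the drop in
variance against the movement of the barycenter. The quarter circle is replaced by
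a geodesic on a cone. The argument does not use Proposition~\ref{prop:arc}, so it
is also a second proof of existence in Hilbert space.

At $k=1$ we have $\sigma=1$, and \eqref{eq:local1} recovers the familiar fact that
barycenters of orbits are fixed. As $k\uparrow\pi/2$, we have
$1/\sigma\sim(\pi/\sqrt{12})(1-\alpha^2)^{-1/2}$. Since Theorem~\ref{thm:local} is
sharp (Proposition~\ref{prop:cone}), the last bound of Theorem~\ref{thm:main} is
optimal near the threshold up to the factor $\sqrt{12}/\pi<1.11$.

\subsection{Structure of the Fixed Point Set}\label{subsec:retract}

The update \eqref{eq:update} involves no choices, so the limit in
Theorem~\ref{thm:main} is a well-defined function of the starting point. Let $R(x)$
denote this limit when $\mu_0=\mu^x$.

\begin{theorem}[H\"older retraction]\label{thm:retract}
Under Assumptions~\ref{ass:amen}--\ref{ass:lip}, $R$ is a retraction of $X$ onto
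$\Fix(S)$. For every bounded set $B$ and all $x,x'\in B$,
\[
d(Rx,Rx')\le\Big(\frac{\pi k}{2}+\frac{2\alpha}{\sqrt{1-\alpha^2}}\Big)\,
\Delta^{1-\eta}\,d(x,x')^{\eta},
\qquad \eta:=1-\frac{\log k}{\log(\pi/2)}\in(0,1],
\]
where $\Delta=\diam(B\cup SB)$. If $m$ is also right invariant, then $R(sx)=R(x)$
for all $s$ and $x$.
\end{theorem}

The proof is in Appendix~\ref{app:retract}. In particular, $\Fix(S)$ is
contractible for every $k<\pi/2$.

\section{Comparison with Other Center Constructions}\label{sec:comparison}

The update \eqref{eq:update} differs from the classical construction in two
respects. It uses whole segments, and it is assessed by a variance. We explain the
role of each in turn.

\subsection{Using the Center Alone}

Suppose that we keep only the endpoint $t=0$, so that the new mixture is $\mu^z$.
By \eqref{eq:var} and invariance,
\[
V(\mu)+d(z,sz)^2\le\mu_y\,d(sz,y)^2=\mu_y\,d(sz,sy)^2\le L(s)^2\,V(\mu).
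\]
It follows that $V(\mu^z)\le(k^2-1)V(\mu)$, which is a contraction when $k<\sqrt2$.
This is the classical threshold.

Orbits and their centers alone cannot give more. Let $e_1,e_2,\dots$ be orthonormal,
put $e_0=0$, and let $Te_j=e_{j+1}$ on the set $\{e_j:j\ge0\}$. Every iterate of $T$
is $\sqrt2$-Lipschitz, and the set contains the barycenter $0$ of every orbit. Yet
$T$ has no fixed point. By Corollary~\ref{cor:single}, this map has no extension to a
self-map of a closed convex set that is uniformly $k$-Lipschitzian with $k<\pi/2$.

\subsection{Using the Worst-case Radius}

One could also apply the update to sets and assess it by the left side of
\eqref{eq:dual}. The set $A$ would then be replaced with
$\{s[z,y]_t:s\in S,\ y\in A,\ t\in[0,1]\}$. Taking $t=1$ shows that the new set
contains $SA$, so its minimax radius does not decrease when $SA=A$. The gain in
Proposition~\ref{prop:contract} comes from the weights, and it is visible only on
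the right side of \eqref{eq:dual}.

For the same reason, we work with all invariant mixtures rather than with those of
the form $\mu^x$. The update combines many orbits, and its definition does not return
a mixture of that form.

\section{Extremal Examples}\label{sec:examples}

We now show that Corollary~\ref{cor:single} and Theorem~\ref{thm:local} cannot be
improved. Let $U$ be the right shift on $\ell_2$, so that $U$ is a linear isometry
whose range is orthogonal to $e_1$. We write $v\in\ell_2$ as $v=ru$, with
$r=\|v\|$ and $\|u\|=1$. The first example is not new \citep{baillon1979}, and we
include it for completeness.

\begin{proposition}[Baillon's map]\label{prop:baillon}
The map $T(ru)=\cos(\pi r/2)\,e_1+\sin(\pi r/2)\,Uu$ sends the closed unit ball of
$\ell_2$ into itself, is uniformly $(\pi/2)$-Lipschitzian, and has no fixed point.
\end{proposition}

Below the threshold, we replace the ball with a cone. Fix $k\in(1,\pi/2)$ and let
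\[
\kappa(\sigma)=k,\qquad \beta=\arcsin\sigma,\qquad\psi=\pi\sigma/2,\qquad
C=\{(h,v)\in\R\oplus\ell_2:\ 0\le h\le1,\ \|v\|\le h\tan\beta\}.
\]
Note that $k\sigma=\sin\psi$ and $\beta\le\psi<\pi/2$. For $(h,ru)\in C$ with $h>0$,
define $\ell>0$ and $\theta\in[0,\pi/2]$ by
\begin{equation}\label{eq:conecoord}
\ell\cos(\sigma\theta)=\frac{\cos\psi}{\cos\beta}\,h,\qquad
\ell\sin(\sigma\theta)=kr .
\end{equation}
Put $T(0,0)=(0,0)$ and
\begin{equation}\label{eq:conemap}
T(h,ru)=\ell\,\big(\cos\beta,\ \sigma(\cos\theta\,e_1+\sin\theta\,Uu)\big).
\end{equation}

\begin{proposition}[Sharpness of the localization]\label{prop:cone}
The map \eqref{eq:conemap} is a uniformly $k$-Lipschitzian self-map of $C$ whose only
fixed point is the origin. It attains equality in \eqref{eq:local1} and in
\eqref{eq:local2}, with both sides positive.
\end{proposition}

Both propositions are proved in Appendix~\ref{app:examples}. Each map sends its domain
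onto part of the boundary, where it acts as a shift. As $k\uparrow\pi/2$, the cone
becomes narrow, and its apex recedes from any orbit of a given radius.

\section{Concluding Remarks}\label{sec:concl}

We have shown that $\pi/2$ is the exact threshold in the fixed point theorem for
uniformly Lipschitzian maps in Hilbert space, and that it remains valid in every
Hadamard space. The proof trades the minimax radius of an orbit for the variance of
an invariant mixture, which can be reduced by averaging along segments. In Hilbert
space, the same construction gives the exact distance bound of
Theorem~\ref{thm:local}.

Several questions are left open. We use amenability to make the updated mixture
invariant, and we do not know whether the threshold for all left reversible
semigroups is $\sqrt2$, $\pi/2$, or a number in between. We also do not know whether
the exponent in Theorem~\ref{thm:retract} is optimal, or whether
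Theorem~\ref{thm:local} holds in all Hadamard spaces. Finally, the segment update can
be defined in any uniformly convex Banach space, and it would be interesting to learn
whether it gives the best constant in $L_p$.

\newpage
\appendix
\numberwithin{equation}{section}
\numberwithin{lemma}{section}

\begin{center}\LARGE Supplementary Appendix\end{center}

\section{Facts about Hadamard Spaces}\label{app:facts}

We use three published results. The first two can be found in
\citet[Section~2]{sturm2003}. For all $x,y,x',y'\in X$ and $t\in[0,1]$,
\begin{align}
d([x,y]_t,[x',y']_t)&\le(1-t)\,d(x,x')+t\,d(y,y'),\label{eq:convex}\\
d(x,y')^2+d(x',y)^2&\le d(x,y)^2+d(x',y')^2+2\,d(x,x')\,d(y,y').\label{eq:quad}
\end{align}
The third is the majorization theorem of \citet{reshetnyak1968}; see also
\citet[Chapter~9]{akp2024}.

\begin{lemma}[Planar majorization]\label{lem:resh}
Let $\xi:[0,\Lambda]\to X$ be a closed curve parametrized by arc length. There are a
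compact convex set $D\subset\R^2$, possibly degenerate, a closed curve
$\tilde\xi:[0,\Lambda]\to D$ that traces its boundary by arc length, and a
$1$-Lipschitz map $F:D\to X$ such that $F\circ\tilde\xi=\xi$.
\end{lemma}

In Hilbert space, \eqref{eq:convex} and \eqref{eq:quad} are elementary and
Lemma~\ref{lem:resh} is not needed.

\section{Proofs of the Main Results}

\paragraph{Vector-valued means.}
Let $\nu$ be a mean on $\Omega$ and let $G:\Omega\to H$ be a bounded map into a Hilbert
space. We write $\nu(G)$ for the vector with
$\langle\nu(G),w\rangle=\nu(\langle G,w\rangle)$ for all $w\in H$. Expanding the square
gives
\begin{equation}\label{eq:pyth}
\nu(\|G\|^2)=\|\nu(G)\|^2+\nu(\|G-\nu(G)\|^2).
\end{equation}

\subsection{Proof of Lemma~\ref{lem:bary}}\label{app:bary}

\begin{proof}
(a) Put $\varphi(x)=\mu_y\,d(x,y)^2$. By Minkowski's inequality, $\sqrt\varphi$ is
$1$-Lipschitz. By \eqref{eq:cat},
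\[
\varphi([x',x]_t)\le(1-t)\varphi(x')+t\varphi(x)-t(1-t)\,d(x',x)^2 .
\]
With $t=1/2$, this shows that every minimizing sequence is Cauchy. Hence $\varphi$ has
a unique minimizer $z$. Now take $x'=z$, bound the left side below by $\varphi(z)$,
divide by $t$, and let $t\downarrow0$. This gives \eqref{eq:var}. In the Hilbert case,
the average of $y$ under $\mu$ lies in $X$ by the separation theorem. The remaining
claims then follow from \eqref{eq:pyth} with $G(y)=y-x$.

(b) Write $z_j=z(\mu_j)$ and fix $s\in S$. For every $y$, we have
$d(sz_j,z_j)\le L(s)\,d(z_j,y)+d(sy,z_j)$. Applying $\mu_j$ and using invariance, we
obtain $d(sz_j,z_j)\le(L(s)+1)\sqrt{V(\mu_j)}$. The right side tends to zero and $s$ is
continuous, so $sp=p$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:arc}}\label{app:arc}

\begin{proof}
First let $\gamma$ and $z$ lie in a Hilbert space. Put $\omega=\pi/2$ and
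$f(t)=\gamma_t-z$. For Lipschitz curves $e$, define
\[
Q(e)=\int_0^1\big(\|e'\|^2-\omega^2\|e\|^2\big)\,dt .
\]
Write $f=g+e$, where $g(t)=\cos(\omega t)f(0)+\sin(\omega t)f(1)$. Then $e(0)=e(1)=0$
and $g''=-\omega^2g$. Integration by parts gives $Q(f)=Q(g)+Q(e)$ and
\[
Q(g)=\langle g'(1),g(1)\rangle-\langle g'(0),g(0)\rangle=-2\omega\langle f(0),f(1)\rangle .
\]
Wirtinger's inequality $\int\|e'\|^2\ge\pi^2\int\|e\|^2$ shows that $Q(e)\ge0$. Since
$\|f'\|\le L$ almost everywhere,
\[
\omega^2\int_0^1\|f\|^2\,dt\le L^2+2\omega\langle f(0),f(1)\rangle .
\]
Dividing by $\omega^2$ gives \eqref{eq:arc}.

For a general Hadamard space, consider the closed curve that follows the geodesic from
$z$ to $\gamma_0$, then $\gamma$, and then the geodesic from $\gamma_1$ to $z$. Let $\xi$
be its parametrization by arc length, starting at $z$, and take $\tilde\xi$ and $F$ from
Lemma~\ref{lem:resh}. The function
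$\lambda(t)=d(z,\gamma_0)+\operatorname{length}(\gamma|_{[0,t]})$ is $L$-Lipschitz, and
$\xi(\lambda(t))=\gamma_t$. Put $\tilde z=\tilde\xi(0)$ and
$\tilde\gamma_t=\tilde\xi(\lambda(t))$, so that $\tilde\gamma$ is an $L$-Lipschitz plane
curve. Because $F$ is $1$-Lipschitz,
\[
d(z,\gamma_t)\le\|\tilde z-\tilde\gamma_t\|,\qquad
d(\gamma_0,\gamma_1)\le\|\tilde\gamma_0-\tilde\gamma_1\| .
\]
For $i=0,1$, the points $\tilde z$ and $\tilde\gamma_i$ are joined by an arc of
$\tilde\xi$ of length $d(z,\gamma_i)$, so $\|\tilde z-\tilde\gamma_i\|\le d(z,\gamma_i)$.
Thus \eqref{eq:arc} for $(\tilde z,\tilde\gamma)$ implies \eqref{eq:arc} for $(z,\gamma)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:contract}}\label{app:contract}

\begin{proof}
Let $A$ carry $\mu$, and write $z=z(\mu)$ and $V=V(\mu)$. The set
$B=\{[z,y]_t:y\in A,\ t\in[0,1]\}$ is bounded, so $SB$ is bounded by
Assumption~\ref{ass:bdd}. Hence $\mu^+$ is a mixture carried by $SB$. Replacing $f$ with
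$f\circ u$ in \eqref{eq:update} amounts to replacing $s$ with $us$. By
Assumption~\ref{ass:amen}, $\mu^+$ is therefore invariant.

Fix $s$ and $y$. The curve $\gamma_t=s[z,y]_t$ runs from $sz$ to $sy$ and is
$L(s)\,d(z,y)$-Lipschitz. By Proposition~\ref{prop:arc},
\begin{equation}\label{eq:pointwise}
\int_0^1d(z,s[z,y]_t)^2\,dt\le\frac4{\pi^2}L(s)^2\,d(z,y)^2
+\frac2\pi\Big\{d(z,sz)^2+d(z,sy)^2-d(sz,sy)^2\Big\}.
\end{equation}
Keep $s$ fixed and apply $\mu_y$. Invariance and \eqref{eq:var} give
\[
\mu_y\,d(z,sy)^2=V,\qquad
\mu_y\,d(sz,sy)^2=\mu_y\,d(sz,y)^2\ge V+d(z,sz)^2 .
\]
The term in braces in \eqref{eq:pointwise} thus has nonpositive mean, and
\[
g(s):=\mu_y\int_0^1d(z,s[z,y]_t)^2\,dt\le\frac4{\pi^2}L(s)^2\,V .
\]
The function $g$ is bounded because $SB$ is bounded. Assumption~\ref{ass:lip} gives
\[
\mu^+_y\,d(z,y)^2=m(g)\le\frac{4k^2}{\pi^2}V=\alpha^2V .
\]
Applying \eqref{eq:var} to $\mu^+$ at the point $z$ proves \eqref{eq:contract}.
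\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:single}}\label{app:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Invariant mixtures exist, since $\mu^x$ is one. Write $z_j=z(\mu_j)$,
$r_j=\sqrt{V(\mu_j)}$, and $K=\alpha/\sqrt{1-\alpha^2}$. Then
$\sqrt{1+K^2}=1/\sqrt{1-\alpha^2}$. By \eqref{eq:contract}, $r_j\le\alpha^jr_0$. By the
Cauchy--Schwarz inequality and \eqref{eq:contract},
\[
d(z_j,z_{j+1})+Kr_{j+1}\le\sqrt{1+K^2}\;\alpha r_j=Kr_j .
\]
Summing over $j$ shows that $(z_j)$ is Cauchy and that its limit $p$ satisfies
$d(z_j,p)\le Kr_j\le K\alpha^jr_0$. This is \eqref{eq:rate}, and $p\in\Fix(S)$ by
Lemma~\ref{lem:bary}(b).

If the ball with center $c$ and radius $\rho$ contains $Sx$, take $\mu_0=\mu^x$. Then
$r_0^2+d(c,z_0)^2\le\rho^2$ by \eqref{eq:var}, and so
$d(c,p)\le d(c,z_0)+Kr_0\le\sqrt{1+K^2}\,\rho$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:single}]
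Let the additive semigroup $S=\{1,2,\dots\}$ act through the iterates of $T$. In case
(a), we may assume $k\ge1$, and Assumptions~\ref{ass:amen}--\ref{ass:lip} hold with any
Banach limit.

In case (b), there are $k\in[1,\pi/2)$ and intervals $I_i\subset S$ with $|I_i|\to\infty$
on which the average of $L(T^n)^2$ is at most $k^2$. Let $m(f)$ be the limit of the
averages of $f$ over $I_i$ along a nonprincipal ultrafilter. Translating $f$ by $u$
changes its average over $I_i$ by at most $2u\sup|f|/|I_i|$, so $m$ is invariant.
Assumption~\ref{ass:lip} holds by the choice of the intervals, and
Assumption~\ref{ass:bdd} holds because $X$ is bounded. In both cases
Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}\label{app:local}

We first bound the length of a curve that avoids the interior of a cone.

\begin{lemma}[Curves outside a cone]\label{lem:cone}
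Let $0<\beta<\pi/2$, and let $(h,a,b):[0,1]\to[0,\infty)^3$ be $L$-Lipschitz for the
Euclidean norm, with $b(0)=0$ and $(h,a,b)(1)=(0,0,1)$. Then
\[
\min_{t\in[0,1]}\Big\{h(t)\tan\beta+\sqrt{a(t)^2+b(t)^2}\Big\}\le\frac{L}{\kappa(\sin\beta)} .
\]
\end{lemma}

\begin{proof}
Call the minimum $\lambda$. Evaluating at $t=1$ shows that $\lambda\le1$. Put
$\varsigma=\sin\beta$, $\varrho=\sqrt{a^2+b^2}$, and
\[
\ell=\frac{\lambda\cos^2\beta}{\sin\beta}-h\cos\beta+\varrho\sin\beta .
\]
Since $\lambda-h\tan\beta\le\varrho$, we have $\varsigma\ell\le\varrho$ on $[0,1]$. Since
$0\le\lambda\le1$, we have $\ell(1)>0$ and $\ell(1)\ge\lambda/\varsigma$.

Let $t_0$ be the largest zero of $\ell$, or $t_0=0$ if there is none. On $(t_0,1]$, both
$\ell$ and $\varrho$ are positive. On this interval we can write
$(a,b)=\varrho(\cos\theta,\sin\theta)$ with $\theta\in[0,\pi/2]$ locally Lipschitz.
Consider $F=\ell\sin(\varsigma\theta)$. By the Cauchy--Schwarz inequality, almost
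everywhere on $(t_0,1]$,
\[
(F')^2\le(\ell')^2+\varsigma^2\ell^2(\theta')^2
\le(h')^2+(\varrho')^2+\varrho^2(\theta')^2
=(h')^2+(a')^2+(b')^2\le L^2 .
\]
Moreover, $F(t)\to0$ as $t\downarrow t_0$. This is clear if $\ell(t_0)=0$. Otherwise
$t_0=0$ and $\varrho(0)>0$, and then $b(0)=0$ forces $\theta(t)\to0$. Finally,
$\theta(1)=\pi/2$, so
\[
L\ge F(1)=\ell(1)\sin(\pi\varsigma/2)\ge\lambda\,\kappa(\varsigma). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Fix $\beta\in(0,\pi/2)$ with $\sin\beta<\sigma$, so that $q:=k/\kappa(\sin\beta)<1$. Let
$\mu$ be an invariant mixture carried by $A$, with barycenter $z$ and $r=\sqrt{V(\mu)}$.
We claim that there is an invariant mixture $\mu'$ with
\begin{equation}\label{eq:step}
\|z(\mu')-z\|\tan\beta+\sqrt{V(\mu')}\le q\,r .
\end{equation}
If $r=0$, take $\mu'=\mu$. Suppose that $r>0$.

For a bounded map $G:S\times A\to H$, define
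\[
\|G\|_*^2=m_s\mu_y\|G(s,y)\|^2,\qquad (PG)(s)=\mu_yG(s,y),\qquad EG=m_s(PG)(s),
\]
and
\[
N(G)=\big(\|EG\|,\ \|PG-EG\|_*,\ \|G-PG\|_*\big)\in[0,\infty)^3 .
\]
Applying \eqref{eq:pyth} first to $\mu$ and then to $m$ shows that the Euclidean norm of
$N(G)$ equals $\|G\|_*$. Each coordinate of $N$ is a seminorm, so
\begin{equation}\label{eq:Nlip}
\|N(G)-N(G')\|\le\|N(G-G')\|=\|G-G'\|_* .
\end{equation}

Put $\Phi_t(s,y)=s((1-t)z+ty)$ and $(h,a,b)(t)=N(\Phi_t-z)$. This curve has the
following properties.
\begin{enumerate}
\item[(i)] It is $kr$-Lipschitz. Indeed,
$\mu_y\|\Phi_t(s,y)-\Phi_{t'}(s,y)\|^2\le L(s)^2r^2|t-t'|^2$ for every $s$, and the left
side is bounded in $s$. The claim follows from Assumption~\ref{ass:lip} and
\eqref{eq:Nlip}.
\item[(ii)] We have $b(0)=0$, because $\Phi_0(s,y)=sz$ does not depend on $y$.
\item[(iii)] We have $(h,a,b)(1)=(0,0,r)$. Indeed, invariance gives
$(P\Phi_1)(s)=z$ and $\mu_y\|sy-z\|^2=r^2$ for every $s$.
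\end{enumerate}
For each $t$, the formula $\mu^{(t)}(f)=m_s\mu_yf(\Phi_t(s,y))$ defines an invariant
mixture, by Assumptions~\ref{ass:amen} and~\ref{ass:bdd}. Its barycenter is $E\Phi_t$, so
\[
\|z(\mu^{(t)})-z\|=h(t),\qquad V(\mu^{(t)})=\|\Phi_t-E\Phi_t\|_*^2=a(t)^2+b(t)^2 .
\]
Lemma~\ref{lem:cone}, applied to $(h,a,b)/r$, gives a value of $t$ for which
$\mu'=\mu^{(t)}$ satisfies \eqref{eq:step}. This proves the claim.

Starting from $\mu_0=\mu$, apply the claim repeatedly to obtain invariant mixtures with
barycenters $z_j$ and variances $r_j^2$. Then $r_j\le q^jr$ and
$\|z_{j+1}-z_j\|\tan\beta\le r_j-r_{j+1}$. Hence $z_j$ converges to a point $p$ with
$\|p-z\|\le r\cot\beta$, and $p\in\Fix(S)$ by Lemma~\ref{lem:bary}(b). Letting
$\sin\beta\uparrow\sigma$ proves \eqref{eq:local1}.

If the ball with center $c$ and radius $\rho$ contains $Sx$, take $\mu=\mu^x$. Then
$\|c-z\|^2+r^2\le\rho^2$ by Lemma~\ref{lem:bary}(a). By \eqref{eq:local1} and the
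Cauchy--Schwarz inequality,
\[
\dist(c,\Fix(S))\le\|c-z\|+\frac{\sqrt{1-\sigma^2}}{\sigma}\,r\le\frac\rho\sigma . \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:retract}}\label{app:retract}

\begin{proof}
Let $\mu_j^x$ be the $j$th update of $\mu^x$, and let $z_j(x)$ be its barycenter. By
Theorem~\ref{thm:main}, $R$ takes values in $\Fix(S)$. If $x\in\Fix(S)$, then every
$\mu_j^x$ is evaluation at $x$, so $R(x)=x$. If $m$ is right invariant, then
$\mu^{sx}=\mu^x$, so $R(sx)=R(x)$.

To compare two starting points, we realize their mixtures on the same space. Put
$\Omega_0=S$, $m^{(0)}=m$, and $Y_0^x(s)=sx$. Recursively, put
$\Omega_{j+1}=S\times\Omega_j\times[0,1]$ and
\[
m^{(j+1)}(f)=m_s\,m^{(j)}_\omega\int_0^1f(s,\omega,t)\,dt,\qquad
Y^x_{j+1}(s,\omega,t)=s\,[z_j(x),Y^x_j(\omega)]_t .
\]
By induction, $Y_j^x$ is bounded and $\mu_j^x(f)=m^{(j)}(f\circ Y_j^x)$.

Fix $x,x'\in B$ with $\delta=d(x,x')>0$. Write
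\[
D_j=m^{(j)}\big(d(Y_j^x,Y_j^{x'})\big),\qquad\delta_j=d(z_j(x),z_j(x')).
\]
Apply \eqref{eq:quad} to the points $z_j(x),Y_j^x,z_j(x'),Y_j^{x'}$, take the mean
$m^{(j)}$, and use \eqref{eq:var} for both terms on the left. The variances cancel,
leaving $2\delta_j^2\le2\delta_jD_j$. Hence $\delta_j\le D_j$.

By Assumption~\ref{ass:lip} and the Cauchy--Schwarz inequality, $m(g)\le k$ for every
bounded $g$ with $0\le g\le L$. Therefore $D_0\le k\delta$ and, by \eqref{eq:convex},
\[
D_{j+1}\le k\int_0^1\{(1-t)\delta_j+tD_j\}\,dt\le kD_j .
\]
It follows that $\delta_j\le k^{j+1}\delta$. Since $V(\mu^x)$ and $V(\mu^{x'})$ are at most
$\Delta^2$, inequality \eqref{eq:rate} gives, for every $j\ge0$,
\[
d(Rx,Rx')\le k^{j+1}\delta+\frac{2\alpha^{j+1}\Delta}{\sqrt{1-\alpha^2}}
=\alpha^j\Big\{k\Big(\frac\pi2\Big)^j\delta+\frac{2\alpha\Delta}{\sqrt{1-\alpha^2}}\Big\}.
\]
Take the least $j\ge0$ with $(\pi/2)^j\delta\ge\Delta$. As $\delta\le\Delta$, we have
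$(\pi/2)^j\delta\le\pi\Delta/2$. As $\alpha=(\pi/2)^{-\eta}$, we have
$\alpha^j\le(\delta/\Delta)^\eta$. Substituting these two bounds completes the proof.
\end{proof}

\subsection{Proofs of Propositions~\ref{prop:baillon} and~\ref{prop:cone}}\label{app:examples}

Each map is continuous on a convex domain and smooth at the interior points with $v\ne0$.
To bound its Lipschitz constant, it suffices to bound its derivative at those points.
Indeed, given $x$ and $x'$ in the domain, choose an interior point $w$ whose
$\ell_2$-component lies outside the span of the $\ell_2$-components of $x$ and $x'$. The
segment from $(1-\varepsilon)x+\varepsilon w$ to $(1-\varepsilon)x'+\varepsilon w$ then
consists of interior points with $v\ne0$, and we can let $\varepsilon\downarrow0$.

We use two elementary identities. For $v=ru$, we have $\|dv\|^2=dr^2+r^2\|du\|^2$. The
vector $w=\cos\theta\,e_1+\sin\theta\,Uu$ has norm one and satisfies
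\begin{equation}\label{eq:sphere}
\|dw\|^2=d\theta^2+\sin^2\theta\,\|du\|^2 ,
\end{equation}
because $e_1$, $Uu$ and $U\,du$ are mutually orthogonal.

\begin{proof}[Proof of Proposition~\ref{prop:baillon}]
By \eqref{eq:sphere} with $\theta=\pi r/2$,
\[
\|dT\|^2=(\pi/2)^2dr^2+\sin^2(\pi r/2)\|du\|^2\le(\pi/2)^2\|dv\|^2 .
\]
The range of $T$ lies in the unit sphere, where $T=U$. Hence $T^n=U^{n-1}T$ is
$(\pi/2)$-Lipschitz. A fixed point would be a unit vector fixed by $U$, and there is none.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cone}]
The inequality $r\le h\tan\beta$ and the identity $k\sigma=\sin\psi$ give
\[
\frac{kr\cos\beta}{h\cos\psi}\le\tan\psi,\qquad
\Big(\frac{h\cos\psi}{\cos\beta}\Big)^2+k^2r^2\le\frac{h^2}{\cos^2\beta}.
\]
Hence \eqref{eq:conecoord} has a unique solution with $\theta\in[0,\pi/2]$, and it satisfies
$\ell\cos\beta\le h$. Thus $T$ maps $C$ into the lateral boundary
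$M=\{(h,v)\in C:\|v\|=h\tan\beta\}$. The map is continuous where $r=0$, because
$\theta=0$ there when $h>0$, and $\ell\to0$ at the origin.

By \eqref{eq:sphere} and \eqref{eq:conecoord},
\begin{align*}
\|dT\|^2&=d\ell^2+\ell^2\sigma^2\,d\theta^2+\ell^2\sigma^2\sin^2\theta\,\|du\|^2\\
&=\frac{\cos^2\psi}{\cos^2\beta}\,dh^2+k^2dr^2+\ell^2\sigma^2\sin^2\theta\,\|du\|^2 .
\end{align*}
Concavity of the sine gives $\ell\sigma\sin\theta\le\ell\sin(\sigma\theta)=kr$. Also
$\cos\psi\le\cos\beta$, since $\psi=(\pi/2)\sin\beta\ge\beta$. Therefore
$\|dT\|^2\le k^2(dh^2+\|dv\|^2)$, and $T$ is $k$-Lipschitz.

On $M$, we have $\ell=h/\cos\beta$ and $\theta=\pi/2$, so $T(h,v)=(h,Uv)$. This is an
isometry of $M$ into itself whose only fixed point is the origin. Consequently every iterate
of $T$ is $k$-Lipschitz, and the origin is the only fixed point of $T$.

Finally, take $x=\cos\beta\,(\cos\beta,\sigma e_1)\in M$ and $c=(1,0)$. Then
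$T^nx=\cos\beta\,(\cos\beta,\sigma e_{n+1})$, and
\[
\|T^nx-c\|^2=\sin^4\beta+\sigma^2\cos^2\beta=\sigma^2 .
\]
The orbit lies in the ball with center $c$ and radius $\rho=\sigma$, while the distance from
$c$ to the fixed point is $1=\rho/\sigma$. This is equality in \eqref{eq:local2}. Since
$e_n\to0$ weakly, the mixture $\mu^x$ has barycenter $(\cos^2\beta,0)$ and
$\sqrt{V(\mu^x)}=\sigma\cos\beta$. Both sides of \eqref{eq:local1} then equal $\cos^2\beta$.
\end{proof}

\end{document}
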